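# Betti numbers and volumes of odd-dimensional arithmetic hyperbolic orbifolds

Claude

*Autonomous unpublished manuscript*

Throughout, $c$ and $C$ denote positive absolute constants, whose values may change from line to line.

**1.** Let $\Gamma$ be a lattice in $\mathrm{Isom}(\mathbf H^n)$, and let $b_i(\Gamma)=\dim H^i(\Gamma,\mathbb Q)$. If $n$ is even and $\Gamma$ is torsion-free, the Gauss–Bonnet theorem bounds the volume in terms of the Betti numbers. The volume estimates of Belolipetsky [B] then show that the total Betti number of a closed arithmetic manifold of large even dimension is at least $n^{cn^2}$. Emery [E] proved that no such manifold of even dimension $n>4$ is a rational homology sphere.

For odd $n$ the Euler characteristic vanishes and, as Emery points out [E, 1.2], there is no evident relation between volume and homology. For $n=3$ there are arithmetic rational homology spheres of arbitrarily large volume [CD]. The earlier lower bounds known to us concern sufficiently deep subgroups of a fixed lattice. They include the nonvanishing theorems of [MR], [L] and [LM], and the growth estimates in congruence towers of [X], [C], [CM] and [KSc]. These give no information about a maximal lattice, and they are not uniform in the commensurability class. In the other direction, for fixed $n$ the Betti numbers are at most linear in the volume (see [S] and [KS] for orbifolds).

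We will prove that in all large odd dimensions the volume of a maximal arithmetic lattice is bounded by a fixed power of one of its Betti numbers. The lattice need not be cocompact.

**Theorem.** *There are absolute constants $c>0$ and $n_0$ with the following property. Let $n\ge n_0$ be odd, and let $r$ be an even integer with $\sqrt n\le r\le cn$. Let $\Gamma$ be a maximal arithmetic lattice in $\mathrm{Isom}(\mathbf H^n)$, defined over a field of degree $d$ and discriminant $D$. Then*
$$b_r(\Gamma)\ \ge\ \mathrm{vol}(\Gamma\backslash\mathbf H^n)^{cr^2/n^2}\qquad\text{and}\qquad b_r(\Gamma)\ \ge\ (n^dD)^{cr^2}.$$

Every arithmetic lattice lies in a maximal one, and restriction to a subgroup of finite index is injective on rational cohomology. Taking $r$ as large as the theorem permits, and using Wang's finiteness theorem [Wa], we obtain the following.

**Corollary.** (i) *Every arithmetic hyperbolic orbifold of odd dimension $n\ge n_0$ has a Betti number which is at least $n^{cn^2}$.*

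(ii) *For each $b$, only finitely many commensurability classes of arithmetic hyperbolic orbifolds, in all odd dimensions $n\ge n_0$ together, contain a member whose total Betti number is at most $b$.*

The order of growth in (i) is the correct one, see 14. We have not computed $n_0$, and we prove nothing about small odd dimensions or about nonarithmetic lattices.

The cohomology classes will be theta lifts, as in Kudla–Millson [KM] and Li [L]. The reduction to parahoric subgroups is that of Borel and Prasad [BP], and the volume is bounded using Prasad's formula [P]. The new point is an estimate for the Gram matrix of the lifts which holds at maximal level, uniformly in the field, and in degrees proportional to $n$.

**2.** From now on $n$ is large, $N=n+1=2m$, and $r=2s$ satisfies $\sqrt n\le r\le cn$ with $c$ small.

By the classification of arithmetic lattices (see [LM]), $\Gamma$ is associated with the following data:

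- a totally real field $k$, with a distinguished real place $v_0$;
- a quaternion algebra $B$ over $k$ which splits at all real places;
- a free right $B$-module $V$ of rank $m$, with a nondegenerate skew-hermitian form $(\ ,\ )$.

The isometry group $G$ of $V$ is $\mathrm O(n,1)$ at $v_0$ and is compact at the other real places. We allow $B=M_2(k)$, which is the case of quadratic forms.

Since $\Gamma$ commensurates the integral points of $G$, each $\gamma\in\Gamma$ is represented by a $k$-rational similitude of $V$. Its multiplier $\lambda(\gamma)$ is totally positive and is well defined modulo squares. The kernel $\Gamma_0$ of $\Gamma\to k^\times/k^{\times2}$ has finite index. We identify $\Gamma_0$ with its inverse image in $G(k)$ when convenient.

Let $\mathbb A$ be the adele ring of $k$, and $\psi$ its standard additive character. For a finite place $v$, let $q=q_v$ be the order of the residue field and $\varpi$ a uniformizer. Let $\Delta$ be the product of the $q_v$ over the places where $B$ ramifies.

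Fix a maximal order $\mathcal O$ in $B$. At the places where $B$ splits, fix isomorphisms $B_v\cong M_2(k_v)$, integral at the finite places. We take the obvious ones if $B=M_2(k)$. For $b\in B_v$, let $|b|_v$ be the operator norm if $v$ is real, the largest absolute value of an entry if $v$ is finite and split, and $|\mathrm{Nrd}\,b|_v^{1/2}$ if $v$ is ramified. Then
$$\prod_v|b|_v\ge1\qquad(0\ne b\in B).\tag{1}$$
This is the product formula, applied to $\mathrm{Nrd}\,b$ if $B$ is a division algebra and to a nonzero entry otherwise.

**3. Lattices at the finite places.** For each finite $v$, the group $\Gamma$ fixes a point of the Bruhat–Tits building of $\mathrm{Spin}(V)$ over $k_v$. For almost all $v$ we take the hyperspecial point defined by one fixed lattice in $V$. Let $P_v$ be the parahoric subgroup attached to the chosen point.

We will choose $\Gamma_0$-stable $\mathcal O_v$-lattices $L_1,\dots,L_s$ in $V_v$. Let $L_{s+i}$ be the dual of $L_i$ for the pairing $\psi_v(\mathrm{Trd}(x,y))$. Write the self-dual volume of $L_i$ as $\tilde w_i^{\,2N}$. We will also choose *weights* $w_i=w_{i,v}$, for $1\le i\le r$, such that
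$$w_{s+i}=w_i^{-1},\qquad w_i/w_j\in q^{\mathbb Z/2},\qquad |\log_q(w_i/\tilde w_i)|\le 1/8.\tag{2}$$

Let $S$ consist of the places dividing $2$ or the different of $k$, and those where $B$ ramifies. For $v\in S$, let $L_1=\dots=L_s$ be any stable lattice, and round $\tilde w_i$ to a nearest element of $q^{\mathbb Z/4}$.

For $v\notin S$ we have $V_v=V_0\oplus V_0$, where $V_0$ is a quadratic space of dimension $N$. The $\mathcal O_v$-lattices are the $L\oplus L$, with $L$ a lattice in $V_0$. We say that $L$ has *type* $j$ if $L\supset L^\#\supset\varpi L$ and $L/L^\#$ has length $j$, where $L^\#$ is the dual lattice. In this case $\tilde w=q^{j/2N}$.

By [BT], the fixed point determines a self-dual chain of $\Gamma_0$-stable lattices. The chain consists of lattices of types $j_1<\dots<j_a$, their duals, and their multiples. The reductive quotient of $P_v$ has, up to isogeny, factors $\mathrm{SO}(j_1)$ and $\mathrm{SO}(N-j_a)$. There are four cases.

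(a) Some type lies in $[N/4,3N/4]$. We use the lattice of that type for all $i\le s$, with $w_i=q^{1/4}$. Put $j(v)=N$.

(b) We are not in case (a), and $j_1<N/4$, $j_a>3N/4$. For $i\le s/2$ we use the lattice of type $j_1$, with $w_i=1$. For $s/2<i\le s$ we use the one of type $j_a$, with $w_i=q^{1/2}$. Put $j(v)=N$.

(c) $j_a<N/4$. We use the lattice of type $j_a$ for all $i\le s$, with $w_i=1$. Put $j(v)=j_a$.

(d) $j_1>3N/4$. If $L$ is the lattice of type $j_1$, we use $\varpi^{-1}L^\#$ for all $i\le s$, with $w_i=q^{1/2}$. This lattice has type $N-j_1$ for $\varpi$ times the form. Put $j(v)=N-j_1$.

In every case (2) holds, and the reductive quotient of $P_v$ has dimension at least $\dim \mathrm{SO}(N-j(v))$. If $j(v)=0$, which is so for almost all $v$, then $P_v$ is hyperspecial.

Finally, at the real places we choose positive weights with $w_{s+i,v}=w_{i,v}^{-1}$, in such a way that $\prod_v w_{i,v}=1$ for every $i$.

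**4. An upper bound for the volume.** The group $\Gamma$ normalizes $\Lambda=\mathrm{Spin}(V)(k)\cap\prod P_v$. Being maximal, it contains the image of $\Lambda$. For the Haar measure in which the compact form has volume $1$, the covolume of $\Lambda$ is, by [P, Theorem 3.7],
$$D^{\dim G/2}\,\mathrm N(\mathfrak d)^{n/2}\Big(\prod_{i=1}^m\frac{m_i!}{(2\pi)^{m_i+1}}\Big)^{d}\prod_v\frac{q_v^{(\dim M_v+\dim\mathcal M_v)/2}}{\#M_v(\mathbb F_{q_v})}.$$
Here the $m_i\le n$ are the exponents of $G$, and $\mathfrak d$ is the relative discriminant of the discriminant extension of $V$. The groups $M_v$ and $\mathcal M_v$ are the reductive quotients of $P_v$ and of a special parahoric subgroup of the quasi-split inner form. Hyperbolic volume is at most $C$ times this measure.

Since $\#M_v(\mathbb F_q)\ge q^{\dim M_v-m}$, the local factor is at most $q^{N^2}$ for $v\in S$, and at most $q^{Nj(v)}$ if $v\notin S$ and $j(v)>0$. The remaining factors have product at most $\zeta_k(2)^m\le 2^{dm}$. Moreover, $\prod_{v\in S}q_v\le2^dD\Delta$, and $\mathrm N(\mathfrak d)$ is at most $4^d$ times the product of the $q_v$ with $v\in S$ or $j(v)>0$. Hence
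$$\mathrm{vol}(\Gamma\backslash\mathbf H^n)\le (n^dD\Delta)^{Cn^2}\prod_{v\notin S}q_v^{Cn\,j(v)}.\tag{3}$$

**5. An auxiliary group.** Let $\mathcal A=M_r(B)$, and let $\Sigma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, with blocks of size $s$. Let $H$ be the group of $h\in\mathcal A$ such that $h\Sigma\,{}^t\bar h=\Sigma$. Let $U\subset H$ be the commutative subgroup of the elements
$$u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad x=-{}^t\bar x.$$
We often write $x$ for $u(x)$. We call $|Y_{ij}|_vw_i/w_j$ the *weighted size* of an entry of $Y\in\mathcal A_v$. As the weights have product $1$, inequality (1) holds for the weighted sizes of a nonzero entry of $Y\in\mathcal A$.

For real $v$, we view $Y$ as the real $2r\times2r$ matrix $(w_iY_{ij}/w_j)$. After an orthogonal change of the last $r$ coordinates, $H(k_v)$ is $\mathrm{Sp}_{2r}(\mathbb R)$ and $U(k_v)$ consists of the $u(X)$ with $X$ symmetric. We write $\|Y\|_v$ for the operator norm and $\|Y\|_2$ for the Hilbert–Schmidt norm.

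For finite $v$, let $\|Y\|_v$ be the largest weighted size of an entry. Let $E_v$ be a ramified quadratic extension of $k_v$. It splits $B_v$ and has value group $q^{\mathbb Z/2}$. By (2), we can therefore embed $\mathcal A_v$ in $M_{2r}(E_v)$ so that $\|\ \|_v$ becomes the maximum norm. The *singular values* of $Y$ are the absolute values of its elementary divisors.

At any place, let $\mu_v(Y)$ be the product of the singular values $t_i$ of $Y$ which exceed $1$. This function is submultiplicative. Put
$$a_v(Y)=\sum_i\log(1+t_i^2)\quad(v\text{ real}),\qquad a_v(Y)=\log\mu_v(Y)\quad(v\text{ finite}),\qquad a=\sum_va_v.$$

For finite $v$, adding an element of norm at most $1$ does not change $a_v$. For real $v$, the usual inequalities for singular values give the following facts.

- Both $a_v(Y+Y')$ and $a_v(YY')$ are at most $C(a_v(Y)+a_v(Y'))$.
- $a_v(ZYZ')\le Ca_v(Y)$ if $Z$ and $Z'$ have bounded norm.
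- $a_v(Y)$ is comparable with $\|Y\|_2^2$ if $Y$ has bounded norm.

If $z$ is a product of $j$ eigenvalues of $Y$, then Weyl's inequality gives
$$j\log2+\log|z|\le a_v(Y)\quad(v\text{ real}),\qquad \log|z|_v\le a_v(Y)\quad(v\text{ finite}).\tag{4}$$

Let $\mathsf H$ be the group of adelic similitudes of $\Sigma$ whose multiplier $\lambda$ is positive at the real places, modulo scalars. Let $\mathsf H_k$ be its subgroup of rational elements. For $h\in\mathsf H$, we always normalize $h_v$ by dividing it by a scalar of absolute value $|\lambda|_v^{1/2}$ (taken in $E_v$ if $v$ is finite). Put
$$\mu(h)=\prod_v\mu_v(h_v),\qquad \ell(h)=\sum_v\ell_v(h_v),$$
where $\ell_v(h)=\min_\pm a_v(h\pm1)$ for real $v$, and $\ell_v=a_v$ for finite $v$. We have $\mu_v(h^{-1})=\mu_v(h)$, and
$$\log\mu(h)\le C(\ell(h)+rd).\tag{5}$$

If $h\in\mathrm{Sp}_{2r}(\mathbb R)$ has singular values $e^{\pm\sigma_i}$, put $\delta(h)=4\sum_i\log\cosh\sigma_i$. The Cartan decomposition shows that $\delta(h)=a_v(P(h))$, where
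$$P\begin{pmatrix}h_1&h_2\\h_3&h_4\end{pmatrix}=\frac12\begin{pmatrix}h_1-h_4&h_2+h_3\\h_2+h_3&h_4-h_1\end{pmatrix}.$$

**6. Theta lifts.** The groups $G$ and $H$ form a dual pair in the symplectic group of $V^r$. Let $\omega$ be the Weil representation of $G(\mathbb A)\times H(\mathbb A)$ on $L^2(V^s(\mathbb A))$, with $G$ acting linearly. For a Schwartz function $\varphi$ and a cusp form $f$ on $H(\mathbb A)$, put
$$\theta_{f,\varphi}(g)=\int_{H(k)\backslash H(\mathbb A)}\ \sum_{x\in V^s}(\omega(g,h)\varphi)(x)\,\overline{f(h)}\,dh.$$

As $N>4r+2$, we are in the convergent range of the Siegel–Weil formula [W]. The Rallis inner product formula [L, Theorem 2.1] says that $\theta_{f,\varphi}$ is square integrable on $G(k)\backslash G(\mathbb A)$, and that for suitable Haar measures
$$\langle\theta_{f,\varphi},\theta_{f',\varphi'}\rangle=\int_{H(\mathbb A)}\langle\omega(h)\varphi,\varphi'\rangle\,\overline{\langle f(\cdot\,h),f'\rangle}\,dh.$$
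The matrix coefficients of $\omega$ occurring here are integrable on $H(\mathbb A)$.

At a real place, let $\pi$ be the holomorphic discrete series representation of scalar weight $m$. (We take its conjugate if the signs of $\psi$ and of the form require this.) The matrix coefficient of its lowest weight vector has absolute value $e^{-N\delta/8}$, and it is integrable because $m>2r$.

Let $F$ be a product of two-sided translates of these coefficients at the real places and a compactly supported locally constant function at the finite places. Then $\sum_{\eta\in H(k)}|F(\eta h)|$ is bounded, and $f(h)=\sum_\eta F(\eta h)$ is a cusp form [Bo]. Put $\xi=\omega(\bar F)\varphi$ and $\Theta(\xi)=\theta_{f,\varphi}$. Unfolding the inner product formula, we get
$$\langle\Theta(\xi),\Theta(\xi')\rangle=\sum_{\eta\in H(k)}\langle\omega(\eta)\xi,\xi'\rangle.\tag{6}$$
In particular, $\Theta$ is a well-defined $G(\mathbb A)$-equivariant linear map on the span $\mathcal D$ of these vectors $\xi$.

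For a rational similitude $\gamma$ of $V$ with totally positive multiplier $\lambda$, let $T_\gamma\varphi(x)=\varphi(\gamma^{-1}x)$. This operator is unitary, and it normalizes $\omega(H(\mathbb A))$, acting as conjugation by $\mathrm{diag}(1,\lambda)$. Hence it preserves $\mathcal D$. By transport of structure,
$$\Theta(T_\gamma\xi)(\gamma g\gamma^{-1})=\Theta(\xi)(g).\tag{7}$$

The adelic quotient may have several components, and we need the following.

**Lemma.** *Let $K_f$ be a compact open subgroup of $G(\mathbb A_f)$. For $K_f$-invariant $\xi,\xi'\in\mathcal D$, the inner product of $\Theta(\xi)$ and $\Theta(\xi')$ over $(G(k)\cap K_f)\backslash G(k\otimes\mathbb R)$ is a fixed positive multiple of* (6).

*Proof.* By strong approximation, $G(k)G(k\otimes\mathbb R)K_f$ contains the image of $\mathrm{Spin}(V)(\mathbb A)$. It is therefore a normal subgroup of $G(\mathbb A)$ with finite abelian quotient. It suffices to show that $\Theta(\xi)\overline{\Theta(\xi')}$ is orthogonal to every nontrivial character $\chi$ of this quotient. This will follow if
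$$\int_{G(k)\backslash G(\mathbb A)}\ \sum_{z\in V^r}\Phi(g^{-1}z)\chi(g)\,dg=0$$
for every Schwartz function $\Phi$ on $V^r(\mathbb A)$.

The integral converges absolutely [W], so we may treat one orbit at a time. The stabilizer $G_z$ contains the isometry group of a nondegenerate submodule of rank $2$. At each finite place, this subgroup realizes all the determinants and spinor norms of $G(k_v)$. So $\chi$ is nontrivial on $G_z(\mathbb A)$, and its integral over $G_z(k)\backslash G_z(\mathbb A)$ vanishes. $\square$

**7. Harmonic forms.** We now choose vectors in $\mathcal D$. At a finite place, let $\varphi_v$ be the characteristic function of $L_1\times\dots\times L_s$, scaled to have norm $1$. At a real place $v\ne v_0$, let $\varphi_v$ be the normalized Gaussian adapted to the coordinates of 5. It is fixed by $G(k_v)$ and is a lowest weight vector for $\pi$.

At $v_0$, identify $V^s$ with $(\mathbb R^{n,1})^r$. For a subset $I\subset\{1,\dots,n\}$ with $r$ elements, let $\varphi_I$ be the Gaussian multiplied by the $r\times r$ minor on the rows $I$, as in [KM]. Let $\xi_{I,v_0}$ be its projection to the lowest weight vectors of the $\pi$-isotypic subspace.

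This projection is nonzero. To see this, let $\mathbf c$ be the lowest weight matrix coefficient of weight $1/2$ on the metaplectic group. The minor is pluriharmonic, so in the positive variables $\varphi_I$ is a lowest weight vector of scalar weight $n/2+1$ (see [KV]). Its normalized matrix coefficient is thus $\mathbf c^{\,n+2}\bar{\mathbf c}$. The coefficient of $\pi$ is $\mathbf c^{\,n+1}$, and the two have inner product $\int|\mathbf c|^{2n+4}>0$.

We scale the $\xi_{I,v_0}$, which all have the same norm, to be unit vectors, and put $\xi_I=\xi_{I,v_0}\otimes\bigotimes_{v\ne v_0}\varphi_v\in\mathcal D$.

The $\xi_I$ transform under $\mathrm O(n)\times\mathrm O(1)$ as the standard basis of $\bigwedge^r\mathbb R^n$. Since $r$ is even, this is the representation which defines $r$-forms on $\mathbf H^n$. So for $g\in H(\mathbb A)$, the restrictions to $G(k_{v_0})$ of the functions $\Theta(\omega(g)\xi_I)$ are the components of a $\Gamma_0$-invariant square integrable $r$-form $\alpha(g)$.

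Under Howe's correspondence of infinitesimal characters [Pr], the parameter $(m-1,\dots,m-r)$ of $\pi$ goes to $(m-1,\dots,1,0)$, which is that of the trivial representation. Hence the Casimir operator kills these functions, and $\alpha(g)$ is harmonic by Kuga's lemma. Put
$$\beta(g)=\sum_{\gamma\in\Gamma/\Gamma_0}\gamma_*\alpha(g).$$
In degrees $r<(n-1)/2$, square integrable harmonic forms on $\Gamma\backslash\mathbf H^n$ inject into cohomology [Z]. So *the forms $\beta(g)$ span a space of dimension at most $b_r(\Gamma)$.*

Let $\gamma_\infty=\gamma/\sqrt{\lambda(\gamma)}\in G(k\otimes\mathbb R)$, and let $T'_\gamma=\omega(\gamma_\infty)^{-1}T_\gamma$. By (7), the form $\gamma_*\alpha(g)$ is attached to the vectors $T'_\gamma\omega(g)\xi_I$. At a real place, $T'_\gamma$ is the action of the normalized matrix $\mathrm{diag}(1,\lambda(\gamma))$, up to a scalar. By (6) and the lemma, $\langle\beta(g),\beta(g')\rangle$ is a fixed positive multiple of
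$$K(g,g')=\sum_{\gamma\in\Gamma/\Gamma_0}\ \sum_{\eta_0\in H(k)/\pm1}\langle\omega(\eta_0)T'_\gamma\,\omega(g)\xi_I,\ \omega(g')\xi_I\rangle .$$
The terms do not depend on $I$. We may divide by $\pm1$ because the $\xi_I$ are even functions.

Distinct pairs $(\gamma,\eta_0)$ give distinct elements $\eta=\eta_0\,\mathrm{diag}(1,\lambda(\gamma))$ of $\mathsf H_k$. We denote the corresponding term by $\Phi_\eta(g,g')$, and put $\Phi_\eta=0$ for the other elements of $\mathsf H_k$. Thus
$$K=\sum_{\eta\in\mathsf H_k}\Phi_\eta,\qquad\Phi_1(g,g)=1.$$
Each $\Phi_\eta$ is a product of local factors $\Phi_{\eta,v}$, which are inner products of unit vectors.

**8. Lemma.** *Let $h=g'^{-1}\eta g$. Then $|\Phi_{\eta,v}(g,g')|\le e^{-N\delta(h_v)/8}$ for real $v$, and $|\Phi_{\eta,v}(g,g')|\le\mu_v(h_v)^{-N/4}$ for finite $v$.*

*Proof.* For real $v$ this is the size of the matrix coefficient of $\pi$.

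Let $v$ be finite. The lattice $M=L_1\times\dots\times L_r$ in $V_v^r$ is self-dual, and $\varphi_v$ is an eigenvector for the elements of the Heisenberg group lying over $M$. We have $\Phi_{\eta,v}=\langle Q\varphi_v,\varphi_v\rangle$, where $Q$ is a unitary operator implementing the symplectic map $\sigma:z\mapsto\gamma zh^{-1}$.

The Heisenberg translates of $\varphi_v$ by representatives of $\sigma M/(M\cap\sigma M)$ are orthonormal. Their inner products with $Q\varphi_v$ all have the same absolute value. By Bessel's inequality,
$$|\Phi_{\eta,v}|\le[M+\sigma M:M]^{-1/2}.$$

Regard $y=h^{-1}$ as a matrix over $B_v$ if $v$ is ramified. If $v$ is split, regard it as a $2r\times 2r$ matrix over $k_v$, and decompose each $L_i$ into its two summands, both of weight $w_i$. Perform Gaussian elimination, always pivoting on an entry of largest weighted size. The normalized weighted sizes of the pivots are the singular values, each counted twice in the ramified case.

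Suppose that $\nu$ singular values exceed $1$, and let $y_{II'}$ be the square submatrix containing the corresponding pivots. With $\epsilon=2$ in the ramified case and $\epsilon=1$ in the split case, we obtain
$$\mu_v(h)=|\lambda(\gamma)|_v^{\nu/2}\,|\mathrm{Nrd}\,y_{II'}|_v\prod_{i\in I}w_i^{\epsilon}\prod_{j\in I'}w_j^{-\epsilon}.$$
Let $M_I$ and $M_{I'}$ be the parts of $M$ in the coordinates $I$ and $I'$. Projecting to the coordinates $I'$, we see that
$$[M+\sigma M:M]\ge \mathrm{vol}(\gamma M_Iy_{II'})/\mathrm{vol}(M_{I'}).$$
This ratio is the $N$-th power of the preceding expression, with $\tilde w$ in place of $w$. By (2), that replacement changes the expression by a factor of at most $q^{\nu/4}$. Every singular value exceeding $1$ is at least $q^{1/2}$, so $q^{\nu/4}\le\mu_v(h)^{1/2}$. The index is therefore at least $\mu_v(h)^{N/2}$. $\square$

**9.** The bound at a real place does not detect rotations. We remedy this by averaging.

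Let $X$ be a random symmetric $r\times r$ matrix with density proportional to $\exp(-r\|X\|_2^2)$. There is an absolute constant $C_0$ such that $\|X\|\le C_0$ with probability at least $1/2$. We condition on this event.

**Lemma.** *For every $T$ there is a $T'$, depending only on $T$, such that for all $h\in\mathrm{Sp}_{2r}(\mathbb R)$,*
$$\mathbb E\exp\big(-T'r\,\delta(u(X)^{-1}hu(X))\big)\le2\exp(-Tr\,\ell_v(h)).$$

*Proof.* Write $\delta=\delta(u(X)^{-1}hu(X))$. Using the singular value decomposition, write $h=h'+h''$, where $h''$ retains the singular values larger than a suitably large absolute constant and $h'$ retains the others. Conjugation by $u(X)$ changes singular values by a bounded factor, so $a_v(h'')\le C\delta$. It follows that $a_v(P(u(X)^{-1}h'u(X)))\le C\delta$.

Let $h_1,\dots,h_4$ be the blocks of $h'$. As $h'$ has bounded norm, we obtain $\|P_1\|_2^2+\|P_2\|_2^2\le C\delta$, where
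$$P_1=h_1-h_4-Xh_3-h_3X,\qquad P_2=h_2+h_3+h_1X-Xh_4-Xh_3X.$$

Put
$$t=\frac{\mathrm{tr}\,h_1+\mathrm{tr}\,h_4}{2r},\qquad y_1=\|h_3\|_2^2,\qquad y_2=\|h_1-t\|_2^2+\|h_4-t\|_2^2.$$
The formula for $P_2$ gives $\|h_2\|_2^2\le C(\delta+y_1+y_2)$. Hence $Y=h-t$ satisfies $a_v(Y)\le C(\delta+y_1+y_2)$. If $J$ is the standard symplectic matrix, then
$$(1-t^2)J=t({}^tYJ+JY)+{}^tYJY.$$
Since $t$ is bounded and $\min_\pm|t\pm1|\le|1-t^2|$, we conclude that
$$\ell_v(h)\le C(\delta+y_1+y_2).$$
It therefore suffices to find, for each $T_1$, a $T_2$ such that $\mathbb E\,e^{-T_2r\delta}\le2e^{-T_1r(y_1+y_2)}$.

For a standard Gaussian symmetric matrix $X_0$ we have $\mathbb E\,X_0ZX_0=({}^tZ+\mathrm{tr}\,Z)/2$. So the linear map $X\mapsto ZX-XZ'$ on symmetric matrices has squared Hilbert–Schmidt norm at least
$$\tfrac r2(\|Z\|_2^2+\|Z'\|_2^2)-\mathrm{tr}\,Z\;\mathrm{tr}\,Z'.$$
Apply this with $(Z,Z')=(h_3,-h_3)$ and with $(Z,Z')=(h_1-t,h_4-t)$. The maps
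$$\mathcal L_1X=h_3X+Xh_3,\qquad \mathcal L_2X=h_1X-Xh_4$$
then satisfy $\|\mathcal L_i\|_2^2\ge ry_i/2$, and they have bounded operator norm. For the unconditioned distribution and any fixed matrix $Z$, Gaussian integration gives
$$\mathbb E\,e^{-\tau r\|\mathcal L_iX+Z\|_2^2}\le\det(1+\tau\mathcal L_i^*\mathcal L_i)^{-1/2}\le e^{-cr\,y_i\log(1+\tau)}.$$

On the conditioning event, $\|P_2\|_2^2\ge\frac12\|h_2+\mathcal L_2X\|_2^2-Cy_1$. Hence, for $1\le\tau_2\le\tau_1\le cT_2$, the Cauchy–Schwarz inequality gives
$$\mathbb E\,e^{-T_2r\delta}\le2\exp\big(-cry_1\log(1+\tau_1)-cry_2\log(1+\tau_2)+C\tau_2ry_1\big).$$
We choose $\tau_2$, then $\tau_1$, and then $T_2$ sufficiently large. $\square$

**10.** We need two counting estimates. The first is additive.

**Lemma.** *Let $g\in U(\mathbb A)$. Then $a(g^{-1}Yg)\ge d\log2$ for every nonzero $Y\in\mathcal A$, and*
$$\sum_{Y\in\mathcal A}\exp\big(-10r\,a(g^{-1}Yg)\big)\le C^{rd}.$$

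*Proof.* Order the entries column by column from left to right, and from bottom to top within a column. Each entry of $g^{-1}Yg$ is the same entry of $Y$ plus a linear expression in earlier ones. So the first nonzero entry is unchanged, and $\prod_v\|g^{-1}Yg\|_v\ge1$ by (1). As $1+t^2\ge2t$, the first assertion follows.

Let $v$ be finite, and let $\mathcal R_v$ be the unit ball of $\mathcal A_v$. An element with $\mu_v=q^{i/2}$ maps a sublattice of colength $i$ of the standard lattice in $E_v^{2r}$ into that lattice. There are at most $q^{2ri}$ such sublattices, and each accounts for at most $q^{2ri}$ classes modulo $\mathcal R_v$. Hence
$$\sum_{\mathcal A_v/\mathcal R_v}\mu_v^{-10r}\le1+q^{-2}.$$
The product of these sums is at most $2^d$. So we may fix the class of $g^{-1}Yg$ modulo $\prod\mathcal R_v$, and bound the sum of the archimedean factors by $C^{rd}$.

Given the earlier entries, $Y_{ij}$ now runs over a coset of
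$$\mathfrak a_{ij}=\{b\in B:\ |b|_vw_i/w_j\le1\text{ for all finite }v\}.$$
We embed $\mathfrak a_{ij}$ in $\mathbb R^{4d}$ using the weights. By (1) and the inequality of arithmetic and geometric means, its nonzero vectors have length at least $\sqrt d$. So at most $(2t+1)^{4d}$ of its vectors have length at most $t\sqrt d$, and $\sum_{b\in\mathfrak a_{ij}}e^{-r|b|^2}\le1+e^{-r/2}$ for large $r$.

If $Q\le Q'$ are positive definite quadratic forms and $\mathfrak c$ is a lattice, Poisson summation gives, for any translate,
$$\sum_{z\in z_0+\mathfrak c}e^{-Q(z)}\le\Big(\frac{\det Q'}{\det Q}\Big)^{1/2}\sum_{z\in\mathfrak c}e^{-Q'(z)}.\tag{8}$$
Given the earlier columns, a column of $g^{-1}Yg$ runs over a translate of a lattice $\mathfrak c\subset\mathbb R^{4rd}$. Applying (8) with $Q=Q'$, one entry at a time, we get
$$\sum_{z\in\mathfrak c}e^{-r|z|^2}\le(1+e^{-r/2})^r\le2.$$

We now sum out the columns, beginning with the last. At a real place, let $Z_v$ be the real matrix formed by the earlier columns, and $z_v$ the $2r\times2$ real matrix of the current one. Put $Q_v=(1+Z_v{}^tZ_v)^{-1}\le1$ and $A_v=\det Q_v^{-1}$. Then
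$$\det(1+Z_v{}^tZ_v+z_v{}^tz_v)\ge A_v\,(1+\mathrm{tr}\,{}^tz_vQ_vz_v).$$
For $p\ge 9r$, write $(1+y)^{-p}=\mathbb E\,e^{-\tau y}$, where $\tau$ has the Gamma distribution with parameter $p$. Note that
$$\mathbb E\max(1,r/\tau)^{2r}\le1+r^{2r}\,\Gamma(p-2r)/\Gamma(p)\le2.$$
Use independent variables $\tau_v$ at the real places, and apply (8) with $Q'=\sum_v\max(\tau_v,r)|z_v|^2$. We find that
$$\sum_z\ \prod_{v\text{ real}}\det(1+Z_v{}^tZ_v+z_v{}^tz_v)^{-p}\le2^{d+1}\prod_{v\text{ real}}A_v^{-(p-1)}.$$
Each step thus lowers the exponent by $1$ and costs a factor $2^{d+1}$. We start with $p=10r$, and there are $r$ columns. $\square$

**11.** The second estimate is multiplicative. Let $\mathcal N$ be the set of $x\in U(\mathbb A)$ with $\|x\|_v\le1$ for all $v$. (Here the norm is that of the off-diagonal block.) Call $x_1,\dots,x_\kappa\in U(\mathbb A)$ *separated* if $x_i-x_j\notin U(k)+\mathcal N$ for $i\ne j$.

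**Lemma.** (i) *If $x_1,\dots,x_\kappa$ are separated, then for every $g'\in\mathsf H$,*
$$\sum_{i=1}^\kappa\ \sum_{\eta\in\mathsf H_k}\mu(g'^{-1}\eta\,u(x_i))^{-10r}\le C^{r^2d}.$$

(ii) *Let $e=s(s-1)/2$, and let $S'$ be the set of places in cases* (a) *and* (b) *of 3. There is a separated family with*
$$\kappa\ge\big((r/C)^{2d}D^2\Delta\big)^e\prod_{v\in S'}q_v^{\,e}.$$

*Proof.* (i) Let $\mathcal U\subset\mathsf H$ be defined by $\mu_v(h)=1$ at the finite places and $\min_\pm\|h\pm1\|_v\le1/100$ at the real places. We claim that the sets $\eta\,u(x_i)\,\mathcal U$ are pairwise disjoint.

Suppose that $h=u(x_i)^{-1}\eta\,u(x_j)\in\mathcal U\mathcal U^{-1}$. The lower left block of $h$ is that of $\eta$, and it vanishes by (1). The diagonal blocks of $h$ are then those of $\eta$. In the same way, (1) shows that their off-diagonal entries vanish, that their diagonal entries all equal one element $b$, and that $b=\bar b$. So $\eta\in U(k)$ and $h\in\mathcal N$. Hence $i=j$, and one more application of (1) gives $\eta=1$. This proves the claim.

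Since $\mu(hh')\le2^{rd}\mu(h)$ for $h'\in\mathcal U$, the sum is at most $C^{r^2d}\,\mathrm{vol}(\mathcal U)^{-1}\int_{\mathsf H}\mu^{-10r}$. We bound the local factors of this expression.

At a finite place, a coset of the group $\{\mu_v=1\}$ with $\mu_v=q^{i/2}$ is determined by a lattice in $E_v^{2r}$. That lattice meets the standard one in a sublattice of colength $i$ in both. There are at most $q^{4ri}$ such lattices, so the local factor is at most $1+q^{-2}$.

At a real place, use the bounded realization of the Siegel space by complex symmetric matrices $Z$ with $\|Z\|<1$. The invariant measure is $\det(1-Z\bar Z)^{-r-1}dZ$, and $\mu_v^{-2}\le\det(1-Z\bar Z)$. So the integral is at most the Lebesgue measure of the domain. A ball $\|Z\|\le c$ has $c^{r(r+1)}$ times this Lebesgue measure, and a ball of radius $c$ in $\mathrm U(r)$ has probability at least $C^{-r^2}$. The local factor is thus at most $C^{r^2}$.

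(ii) Take a maximal separated family. The $\kappa$ translates of $\mathcal N$ by its members cover $U(k)\backslash U(\mathbb A)$. Project to the $e$ entries $x_{ij}$ with $i<j\le s$, which are arbitrary elements of $B$.

At each real place, the image of $\mathcal N$ lies in a Euclidean ball of radius $\sqrt r$ in $\mathbb R^{4e}$, and this ball has volume at most $(C/r)^{2e}$. Therefore
$$\kappa\ge(r/C)^{2de}\prod_{i<j}\mathrm{covol}(\mathfrak a_{i,s+j}).$$

The order $\mathcal O$ has covolume $D^2\Delta$, and the weights have product $1$. So the covolume of $\mathfrak a_{i,s+j}$ is $D^2\Delta$, multiplied by $q_v^2$ for each finite split place at which $w_iw_j\notin q_v^{\mathbb Z}$. For $v\in S'$, this condition holds for at least $e/2$ of the pairs $i<j$. $\square$

**12. Proposition.** *If $N/r$ exceeds a suitable absolute constant, then the mean value of $K(g,g)$ over $g\in U(k)\backslash U(\mathbb A)$ is at least $1/2$.*

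*Proof.* Let $T$ be a large absolute constant. We bound the terms with $\eta\ne1$ by Lemma 8, and sum these bounds over all $\eta\neq 1$ in $\mathsf H_k$. The resulting function of $g$ is $U(k)$-invariant. Its mean does not change if we replace $g$ by $gu(X)$, where $X$ has independent components as in 9 at the real places. By Lemma 9, it is enough to prove that for every $g\in U(\mathbb A)$,
$$2^d\sum_{\eta\ne1}\exp\big(-Tr\,\ell(g^{-1}\eta g)\big)\le\tfrac12.\tag{9}$$
Put $h=g^{-1}\eta g$, and let $c_1$ be a small absolute constant, independent of $T$.

If $\ell(h)\ge c_1rd$, then $\log\mu(h)\le C\ell(h)$ by (5). By Lemma 11(i) with $\kappa=1$, these terms have sum at most
$$C^{r^2d}\exp\big(-(T-C)c_1r^2d\big).$$

Now suppose that $\ell(h)<c_1rd$. Represent $\eta$ by a similitude with multiplier $\lambda$, and put $Y=\eta^2/\lambda-1\in\mathcal A$. The inequalities of 5 give $a(g^{-1}Yg)\le C\ell(h)$. The product of the $j$ nonzero reduced eigenvalues of $Y$ lies in $k^\times$. So (4) and the product formula give $jd\log2\le C\ell(h)$. Hence $j\le r$ if $c_1$ is small, and a square root of $\lambda$ is an eigenvalue of $\eta$ of multiplicity at least $r/2$.

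If $\lambda$ were not a square in $k$, both of its square roots would have this property. Then (4) would give $\ell_v(h)\ge r\log2$ at every real place, contrary to our assumption.

We may therefore choose the representative $\eta$ in $H(k)$, with the eigenvalue $1$ of multiplicity at least $r/2$. At each real place we then have $a_v(h+1)\ge r\log2$, and so
$$a_v(h-1)\le C(a_v(h+1)+r)\le Ca_v(h+1).$$
Thus $a(g^{-1}(\eta-1)g)\le C\ell(h)$. As $\eta-1\ne0$, the two assertions of Lemma 10 show that these terms have sum at most
$$C^{rd}\exp\big(-(T/C-10)\,rd\log2\big).$$
For large $T$, the two bounds imply (9). $\square$

**13. Proof of the theorem.** Let $S''$ be the set of places in cases (c) and (d) of 3 with $j(v)>0$. For $v\in S''$, let $y_v$ be uniformly distributed in the unit ball of $U(k_v)$, and put
$$p_v=\mathbb E\,|\langle\omega(u(y_v))\varphi_v,\varphi_v\rangle|.$$

After scaling by $\varpi^{-1}$ in case (d), $y_v$ is an integral symmetric $r\times r$ matrix. If its reduction has rank $\rho$, the inner product is a normalized Gauss sum of a quadratic form of rank $j(v)\rho$ over $\mathbb F_q$. It has absolute value $q^{-j(v)\rho/2}$.

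There are at most $4q^{r^2/4}$ subspaces of dimension $r/2$ in $\mathbb F_q^r$, and each lies in the kernel with probability at most $q^{-3r^2/8}$. Therefore
$$p_v\le q^{-j(v)r/4}+4q^{-r^2/8}\le q^{-cr^2j(v)/n}.\tag{10}$$

Decompose $\varphi_v$ into eigenvectors $\varphi_{v,\chi}$ for the unit ball of $U(k_v)$. For any unit vector $\varphi'$, we have
$$\mathbb E\,|\langle\omega(u(y_v))\varphi_v,\varphi'\rangle|^2=\sum_\chi|\langle\varphi_{v,\chi},\varphi'\rangle|^2\le\max_\chi\|\varphi_{v,\chi}\|^2\le p_v.\tag{11}$$

Take $x_1,\dots,x_\kappa$ as in Lemma 11(ii). Consider the random element $g=u(x+x_i+y)$, where $i$ is uniform and $y=(y_v)_{v\in S''}$ has independent components. By Proposition 12, we can fix $x\in U(\mathbb A)$ so that $\mathbb E\,K(g,g)\ge1/2$. Let $g'$ be an independent copy of $g$.

We may assume that $N\ge80r$. Since $\cosh\sigma\ge e^{\sigma}/2$, Lemma 8 gives
$$|\Phi_\eta(g,g')|^{1/2}\le C^{r^2d}\mu(g'^{-1}\eta g)^{-10r}.$$
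The right side does not depend on $y$. By Lemma 11(i), it follows that $|K(g,g')|\le C^{r^2d}$.

On the other hand, (11) shows that the mean of $|\Phi_\eta(g,g')|^{1/2}$ over $y$ is at most $\prod_{v\in S''}p_v^{1/4}$. We multiply these two estimates for $|\Phi_\eta|^{1/2}$, and apply Lemma 11(i) to the separated family $(x+x_i)$. This gives
$$\mathbb E\,|K(g,g')|^2\le C^{r^2d}\,\mathbb E\,|K(g,g')|\le C^{r^2d}\,\kappa^{-1}\prod_{v\in S''}p_v^{1/4}.$$

The covariance operator of the random form $\beta(g)$ has rank at most $b_r(\Gamma)$. The Cauchy–Schwarz inequality for its eigenvalues says that
$$\big(\mathbb E\,K(g,g)\big)^2\le b_r(\Gamma)\;\mathbb E\,|K(g,g')|^2.$$
Thus $b_r(\Gamma)\ge C^{-r^2d}\,\kappa\prod_{v\in S''}p_v^{-1/4}$. We have $e\ge r^2/9$, and $r\ge\sqrt n$ is large. So Lemma 11(ii) and (10) yield
$$b_r(\Gamma)\ge(n^dD\Delta)^{cr^2}\prod_{v\notin S}q_v^{\,cr^2j(v)/n}.$$
This contains the second inequality of the theorem. Comparison with (3) gives the first. $\square$

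**14. Remark.** *For large odd $n$, the least total Betti number of a closed arithmetic hyperbolic $n$-manifold lies between $n^{cn^2}$ and $n^{Cn^2}$.*

The lower bound is part (i) of the corollary. For the upper bound, take the form $x_1^2+\dots+x_n^2-\sqrt2\,x_0^2$ over $\mathbb Q(\sqrt2)$. Choose $\Lambda$ as in 4, with $P_v$ the stabilizer of the standard lattice at every odd place. Let $\Pi$ be the image of its congruence subgroup of level $11$. By the volume formula, $\Pi$ has covolume at most $n^{Cn^2}$.

If $z$ is an eigenvalue of an element of $\Pi$, then $(z-1)/11$ is an algebraic integer. If the element has translation length at most $2$, all conjugates of this integer have absolute value less than $1$, so $z=1$. As the form is anisotropic, the element is trivial. Hence $\Pi\backslash\mathbf H^n$ is a closed manifold of injectivity radius at least $1$.

Cover this manifold by the balls of radius $1/2$ about a maximal $1/2$-separated set. The nerve has at most $n^{Cn^2}$ vertices, each of degree at most $C^n$. It therefore has at most $n^{Cn^2}$ simplices of dimension at most $n$, and this bounds the Betti numbers.
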